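\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\wT}{\widetilde{T}}
\newcommand{\wW}{\widetilde{W}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Hol}{\operatorname{Hol}}
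\newcommand{\FT}{\operatorname{FT}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\CH}{\mathrm{CH}}

\title{Mirror fibers and Legendrian lifts of monotone Lagrangian tori in projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be any monotone Lagrangian torus in $\CP^n$, $n\geq2$, and let $W$ be its disk potential. We prove that the interior cohomology of the fibers of $W$ is the rank $n$ variation of Hodge structure of the Dwork family. Moreover, every fiber away from the $n+1$ conifold values is irreducible and has geometric genus one. The proof extracts algebraic cycles from filtered Floer homology and applies this to the unitary map exchanging the factors of the join of $L$ with the Clifford torus. As an application, we show that the Legendrian lift of $L$ to the standard contact sphere has no exact Lagrangian filling. Nothing is assumed about the Maslov class, the orientability, or the topology of the filling.
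\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n\geq2$ and $N=n+1$. We view the Hopf fibration $S^{2n+1}\to\CP^n$ as a prequantization bundle, with the sphere $S^{2n+1}=\partial B^{2n+2}\subset\C^N$ scaled so that the fibers have action $N$. Let $L\subset\CP^n$ be a monotone Lagrangian torus with a spin structure. In this normalization, a disk of Maslov index $2$ has area $1$. Counting holomorphic disks of Maslov index $2$ gives a Laurent polynomial
\[
W:T\longrightarrow\C,\qquad T:=\Hom(\H_1(L),\C^*)\cong(\C^*)^n,
\]
the disk potential of $L$. A change of spin structure translates $W$ by a $2$-torsion point of $T$. We write
\[
Z_s:=W^{-1}(s),\qquad \Omega:=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n},\qquad \eta_s:=\frac{\Omega}{dW}\Big|_{Z_s}.
\]
For the Clifford torus $L_0$ with its standard spin structure, the fibers are
\[
Y_s=\{y\in(\C^*)^N\mid y_1+\dots+y_N=s,\ y_1\cdots y_N=1\},
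\]
and we denote the corresponding forms by $\eta^0_s$. Up to birational equivalence, this is the usual finite quotient of the Dwork family. For $s^N\neq N^N$, the weight $n-1$ parts of $\H^{n-1}(Y_s;\Q)$ form a variation of Hodge structure $\V$ of rank $n$, with all Hodge numbers equal to $1$.

The \emph{interior cohomology} $\H^*_!(Z)$ of a smooth variety $Z$ is the image of $\H^*_c(Z)\to\H^*(Z)$. The \emph{geometric genus} of $Z$ is the dimension of the space of holomorphic top forms on a smooth compactification.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $L\subset\CP^n$ be a monotone Lagrangian torus.
\begin{enumerate}[(a)]
\item Over the complement of a finite subset of $\C$, the groups $\H^{n-1}_!(Z_s;\Q)$ form a variation of Hodge structure isomorphic to $\V$. The isomorphism takes $\eta_s$ to a nonzero constant multiple of $\eta_s^0$.
\item For every $s$ with $s^N\neq N^N$, the fiber $Z_s$ is smooth, irreducible, and of geometric genus one. The holomorphic top forms on a smooth compactification are the multiples of $\eta_s$.
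\end{enumerate}
\end{theorem}

There are infinitely many monotone tori in $\CP^n$ with pairwise different potentials \cite{Via16,CHW23}. Mirror symmetry predicts that all such potentials are restrictions of a single pencil of Calabi--Yau varieties to torus charts; this is conjectured in \cite[Section 1]{Ton18}. For tori obtained from $L_0$ by mutations, it follows from wall-crossing. The case $n=2$ is studied in the recent preprint \cite{Pre26}. For $n\geq3$ we know of no way to relate a given torus to $L_0$ geometrically. Theorem \ref{thm:main} establishes the prediction at the level of Hodge structures, for all tori and all $n$. We do not prove that $Z_s$ is birational to $Y_s$, or that it has Kodaira dimension zero.

The closest earlier result is Tonkonog's theorem \cite{Ton18} that the constant terms of the powers of $W$ are independent of $L$. It determines one period of $\eta_s$, and we use it to show that $\V$ occurs in the cohomology of $Z_s$. It gives no upper bound on this cohomology. For example, substituting $x_i\mapsto x_i^k$ in the Clifford potential preserves all constant terms and produces fibers of arbitrarily large genus.

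Our upper bound comes from the join $L*L_0\subset\CP^{2n+1}$. This torus is Hamiltonian isotopic to $L_0*L$, and the two meet along circles. We show that the Euler characteristic of Floer homology in an action window of length $1$ is a Hamiltonian invariant, with values in a Grothendieck group of coherent sheaves. For the join, this gives a decomposition of the diagonal in the spirit of Bloch and Srinivas \cite{BS83}. On the mirror side, joining with $L_0$ is an iterated Fourier transform, as in Katz's theory of hypergeometric modules \cite{Kat90}, so it can be undone.

\subsection{Exact Lagrangian fillings of Legendrian lifts}

The torus $L$ has a connected Legendrian lift $\cL\subset S^{2n+1}$, which covers it $N$ times \cite{DRG23}. An exact filling of $\cL$ is a compact exact Lagrangian submanifold of $B^{2n+2}$ with boundary $\cL$ which is cylindrical near the boundary.

\begin{theorem}\label{thm:filling}
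The Legendrian lift of a monotone Lagrangian torus in $\CP^n$, $n\geq2$, has no exact Lagrangian filling.
\end{theorem}

For the Clifford torus, this is due to Dimitroglou Rizell \cite{DR11} and Treumann--Zaslow \cite{TZ18} when $n=2$, and to Blakey--Chanda--Sun--Woodward \cite{BCSW24} for all $n\geq2$. Dimitroglou Rizell and Golovko \cite{DRG23} proved that the lifts of the Clifford and Chekanov tori in $\CP^2$ are subloose, hence not exactly fillable, and they expect the same for every monotone torus in $\CP^2$. Bae, Kang, and Kim \cite[Sections 1.5 and 6.4]{BKK26} used Rabinowitz Floer homology to exclude fillings of Maslov class zero for a class of Lagrangians, not necessarily tori, with nonvanishing quantum homology. They raised the problem of treating general fillings. Theorem \ref{thm:filling} solves it for tori, without any hypothesis on quantum homology.

The proof is given in Section \ref{sec:filling}. We show that a filling would force $Z_0$ to contain a translated subtorus of codimension one, which Theorem \ref{thm:main}.(b) forbids. In Section \ref{sec:examples} we construct fillable lifts of a nonmonotone torus and of a monotone Lagrangian other than a torus. Thus neither hypothesis can be dropped.

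\begin{remark}
By \cite{BCSW24}, the augmentation variety of $\cL$ is the image of $Z_0$ under an isogeny. It is therefore always irreducible.
\end{remark}

\section{Disk potentials}

For a monotone Lagrangian torus with a spin structure and a relative class $\beta$ of Maslov index $\mu(\beta)=2$, let $n_\beta\in\Z$ be the count of holomorphic disks in the class $\beta$ through a generic boundary point. It does not depend on the generic tame almost complex structure. The potential is $\sum n_\beta x^{\partial\beta}$. We use the orientation convention in which Clifford tori and product tori with their standard spin structures have positive counts \cite{Cho04}. A spin structure on the base of a principal torus bundle lifts to the total space through the invariant framing of the fibers, and we always use this lift.

We need the following known results.
\begin{enumerate}[(P1)]
\item If the potential of a monotone torus has a critical point over a field, then the Floer cohomology of the torus with this local system is nonzero \cite{BC09,BC12}.
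\item Every critical value $s\in\C$ of $W$ is an eigenvalue of quantum multiplication by $c_1(\CP^n)$, that is, $s^N=N^N$; see \cite[Section 6]{Aur07} and \cite{She16}.
\item The constant term of $W^k$ is $(Nj)!/(j!)^N$ if $k=Nj$, and it is zero if $N$ does not divide $k$. This is \cite[Theorem 1.1]{Ton18} for $\CP^n$. In particular, $W$ is not constant.
\end{enumerate}

\subsection{Lifting to the sphere}

Let $\Gamma\subset S^{2n+1}$ be the preimage of $L$. The Euler class of $\Gamma\to L$ is torsion and hence zero, so $\Gamma$ is a Lagrangian torus in $\C^N$. Lifting disks to the sphere identifies $\H_2(\CP^n,L)$ with $\H_2(\C^N,\Gamma)=\H_1(\Gamma)$. This preserves area and Maslov index, and it takes the class $\ell$ of a line to the Hopf fiber. We set
\[
\wT:=\Hom(\H_2(\CP^n,L),\C^*),\qquad \wW(x):=\sum_{\mu(\beta)=2}n_\beta x^\beta,\qquad h(x):=x^\ell .
\]
Then $T=\{h=1\}$ and $W=\wW|_T$. The group $\G:=\C^*$ acts on $\wT$ by $(t\cdot x)^\beta=t^{\mu(\beta)/2}x^\beta$, and
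\begin{equation}\label{eq:weights}
\wW(t\cdot x)=t\,\wW(x),\qquad h(t\cdot x)=t^Nh(x).
\end{equation}
Objects associated with $L_0$ carry the subscript $0$. Thus $\wT_0=\G^N$, $\wW_0=y_1+\dots+y_N$, and $h_0=y_1\cdots y_N$.

\begin{lemma}\label{lem:lift}
The potential of $\Gamma\subset\C^N$ is $\wW$. In particular, $\wW$ has no critical point over any field.
\end{lemma}
\begin{proof}
We use the lifting argument of \cite{BK13}. A disk with boundary on $\Gamma$ which is holomorphic for the standard structure $i$ lies in the ball. If it passes through the origin, its area is at least $N$ by Lelong's inequality. Disks of area $1$ cannot bubble, so they all lie in a compact spherical shell in $\C^N\setminus\{0\}$.

An almost complex structure $J$ on $\CP^n$ lifts to a $\C^*$-invariant structure $\tilde J$ on $\C^N\setminus\{0\}$, equal to $J$ on the contact distribution and to $i$ on the lines through the origin. Every $J$-holomorphic disk with boundary on $L$ has a $\tilde J$-holomorphic lift with boundary on $\Gamma$, unique up to the Hopf action. Indeed, after holomorphically trivializing the pulled-back $\C^*$-bundle, this is a Dirichlet problem for the logarithm of the norm. The lift depends continuously on $J$ and on the disk.

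Take $J$ regular and $C^\infty$-close to the standard structure, and cut off $\tilde J$ to $i$ outside a larger shell. By Gromov compactness, both the lifts of $J$-holomorphic disks of area $1$ and the disks of area $1$ for the cut-off structure stay where the two structures agree. So these are the same disks. The linearized operator of a lift is an extension of that of its projection by the standard operator $\bar\partial$ on $(\C,i\R)$. The latter is surjective, and its kernel evaluates isomorphically onto the Hopf direction. Hence the lifts are regular and are counted with the same signs.

The last assertion follows from (P1), since $\Gamma$ is displaceable.
\end{proof}

We define the \emph{join} of $L$ and $L_0$ by
\[
M=L*L_0:=\{[z:z']\in\CP^{2n+1}\mid z\in\Gamma,\ z'\in\Gamma_0\}.
\]
It is a trivial principal circle bundle over $L\times L_0$ for the action $[z:z']\mapsto[e^{i\theta}z:z']$, and we give it the lifted spin structure. Its preimage in the sphere is the monotone torus $\Gamma\times\Gamma_0\subset\C^{2N}$ with the product spin structure. For a split almost complex structure, a disk of Maslov index $2$ on $\Gamma\times\Gamma_0$ is constant in one factor. Applying Lemma \ref{lem:lift} to $L$, $L_0$, and $M$, we obtain the following.

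\begin{cor}\label{cor:join}
The join $M$ is a monotone Lagrangian torus. Its torus of local systems and its potential are
\[
T_M=\{(x,y)\in\wT\times\wT_0\mid h(x)h_0(y)=1\},\qquad W_M(x,y)=\wW(x)+\wW_0(y).
\]
\end{cor}

\subsection{The Dwork variation}\label{sec:dwork}

The following facts are classical; see \cite{Bat93,Kat09}. For $s^N\neq N^N$, the varieties $Y_s$ have a simultaneous smooth compactification, and $\V$ is a polarized variation of Hodge structure. The quotient $\H^{n-1}(Y_s;\Q)/\V_s$ is a constant local system, and $\eta^0_s$ spans $\V_s^{n-1,0}$. The periods of $s\eta^0_s$ identify the dual of $\V_\C$ with the solutions of the hypergeometric equation of
\[
{}_nF_{n-1}\big(\tfrac1N,\dots,\tfrac nN;1,\dots,1;z\big),\qquad z=(N/s)^N.
\]
In particular, up to a constant, one period of $\eta_s^0$ near $s=\infty$ is
\begin{equation}\label{eq:period}
\varpi(s)=\sum_{j\geq0}\frac{(Nj)!}{(j!)^N}\,s^{-Nj-1}.
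\end{equation}

All exponents at $z=0$ vanish, and the monodromy of $\V$ at $s=\infty$ is a single Jordan block of size $n$. Since $\V_\C$ is semisimple, it is irreducible, and it remains so on every Zariski open set. The exponents at $z=1$ are $0,1,\dots,n-2$ and $\frac n2-1$.

The squared $L^2$-norm $\|\eta^0_s\|^2$ is a Hermitian expression in the periods. It is therefore locally bounded where $s^N\neq N^N$, grows at most like a power of a logarithm at the remaining points of $\C$, and is $O(|s|^{-2}\log^{2n}|s|)$ at infinity. Hence
\begin{equation}\label{eq:integrable}
\int_\C\|\eta^0_s\|^2(1+|s|)^{-\epsilon}\,|ds\wedge d\bar s|<\infty\qquad\text{for every }\epsilon>0.
\end{equation}

\section{Filtered Floer homology and algebraic cycles}

Let $M\subset\CP^m$ be the join, so that $m=2n+1$. We write
\[
R:=\C[T_M\times T_M],\qquad w(\xi,\xi'):=W_M(\xi)-W_M(\xi'),\qquad \Sigma:=\{w=0\}\subset T_M\times T_M.
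\]
The hypersurface $\Sigma$ contains the diagonal $\Delta$. Let $G_0(\Sigma)$ be the Grothendieck group of finitely generated $R/(w)$-modules.

\subsection{Floer homology in a window of length one}

Let $H$ be a time-dependent Hamiltonian on $\CP^m$. Every chord of $H$ from $M$ to $M$ has a capping, and its action is well-defined modulo $\Z$. The set $\Spec(H)\subset\R$ of all action values is closed and $\Z$-invariant. It has measure zero by Sard's theorem, and it is upper semicontinuous in $H$ for the $C^2$-topology.

Suppose that $H$ is nondegenerate, and choose a generic time-dependent almost complex structure. Let $C$ be the free $\Z_2$-graded $R$-module generated by the chords. The Floer operator $\partial$ counts rigid strips, weighted by parallel transport for the local system $\xi$ along one boundary component and for $\xi'$ along the other. Disks of Maslov index $2$ bubbling off constant strips give $\partial^2=\pm w$; see \cite{Oh93,She16,CHL19}. The sign depends on conventions, and we absorb it into $w$.

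Fix $a\notin\Spec(H)$, and let $\cA(c)$ be the action value of a chord $c$ that lies in $(a,a+1)$. A strip from $c$ to $c'$ has energy $\cA(c)-\cA(c')+k$ for an integer $k$, and $k\geq0$ because energy is nonnegative. Sorting the strips by $k$, we write $\partial=\partial_0+\partial_1+\cdots$. Energy is constant on each component of a moduli space, and disks of Maslov index $2$ have area $1$. Therefore
\begin{equation}\label{eq:curved}
\partial_0^2=0,\qquad \partial_0\partial_1+\partial_1\partial_0=w.
\end{equation}
So $w$ annihilates the homology of $(C,\partial_0)$, and we can define
\[
\kappa(H):=[\H_{\mathrm{even}}(C,\partial_0)]-[\H_{\mathrm{odd}}(C,\partial_0)]\in G_0(\Sigma)/\Z[\cO_\Sigma].
\]

\begin{lemma}\label{lem:window}
The class $\kappa(H)$ is independent of $a$.
\end{lemma}
\begin{proof}
Let $a$ increase past one point of $\Spec(H)$. Write $C=P\oplus Q$, where $P$ is spanned by the chords with this action value and $Q$ by the others. Before the crossing, $P$ lies at the bottom of the window. So $\partial_0$ vanishes on $P$, and it has components $\partial_Q:Q\to Q$ and $g:Q\to P$. After the crossing, $P$ lies at the top. The new operator $\partial_0'$ has components $\partial_Q$ and $f:P\to Q$, where $f$ is a component of the old $\partial_1$. The component of \eqref{eq:curved} from $P$ to $P$ says that $gf=w$.

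We thus have chain maps $f:P[-1]\to Q$ and $g:Q\to P[1]$ with
\[
\operatorname{Cone}(f)=(C,\partial_0'),\qquad \operatorname{Cone}(g)=(C,\partial_0)[1].
\]
They fit into an exact triangle $\operatorname{Cone}(f)\to\operatorname{Cone}(gf)\to\operatorname{Cone}(g)$. The homology of the middle term is a free $R/(w)$-module. By the resulting exact hexagon of $R/(w)$-modules, the two Euler characteristics differ by a multiple of $[\cO_\Sigma]$.
\end{proof}

The next argument is modeled on the use of action filtrations to prove invariance of Whitehead torsion in \cite{AK18}.

\begin{prop}\label{prop:invariance}
The class $\kappa(H)$ is independent of $H$ and of the almost complex structure.
\end{prop}
\begin{proof}
Fix a possibly degenerate $H$ and $a\notin\Spec(H)$. Choose $\epsilon>0$ and a $C^2$-neighborhood of $H$ whose members have no action value in $[a-3\epsilon,a+3\epsilon]$ and differ from each other by less than $\epsilon$ pointwise. Take two nondegenerate members, with any generic almost complex structures. Consider the continuation equations given by linear interpolation between them, together with the usual homotopies from their compositions to the identity.

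A solution from $c$ to $c'$ has topological energy $\cA(c)-\cA(c')+k$, where the integer $k$ is additive under breaking. Its geometric energy $E$ satisfies
\[
0\leq E\leq\cA(c)-\cA(c')+k+2\epsilon<k+1-4\epsilon.
\]
Thus $k\geq0$, and solutions with $k=0$ have too little energy to bubble. Counting these solutions gives a chain homotopy equivalence between the two complexes $(C,\partial_0)$. By Lemma \ref{lem:window}, $\kappa$ is constant on the nondegenerate members of the neighborhood. The claim follows because nondegenerate Hamiltonians are dense in the connected space of all Hamiltonians.
\end{proof}

\subsection{Exchanging the factors of the join}\label{sec:swap}

We recall the local description of the Floer complex of a clean intersection; see \cite{Flo89,Poz99}, and \cite[Chapter 8]{FOOO09} for orientations. Suppose that two Lagrangians with rank one local systems $E$ and $E'$ meet cleanly along $X$. Perturb one of them by a small Morse function on $X$. For a suitable almost complex structure, the strips of small energy stay near $X$ and correspond to gradient lines. They compute the Morse complex of $X$ with coefficients in
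\begin{equation}\label{eq:clean}
\Hom(E,E')|_X\otimes\varepsilon,
\end{equation}
where $\varepsilon$ is a local system of signs, determined by the tangent spaces and the spin structures along $X$. These strips are regular, so their counts survive a small generic perturbation of the almost complex structure.

Writing $\xi=(x,y)$ and $\xi'=(x',y')$ as in Corollary \ref{cor:join}, we set
\[
\Sigma':=\{(\xi,\xi')\in\Sigma\mid h(x)=h_0(y')\}.
\]
Note that $h_0(y)=h(x')$ on $\Sigma'$ as well.

\begin{prop}\label{prop:diagonal}
The class $[\Delta]$ lies in the image of the map of Chow groups $\CH_m(\Sigma')_\Q\to\CH_m(\Sigma)_\Q$.
\end{prop}
\begin{proof}
We compute $\kappa$ twice. First let $H$ be a small Morse perturbation of $0$, and take $a=-\frac12$. Then $(C,\partial_0)$ computes the homology of the torus $M$ with coefficients in $\xi^{-1}\xi'$. This is the Koszul homology of the regular sequence $\xi_i'/\xi_i-1$, $1\leq i\leq m$. Hence $\kappa=\pm[\cO_\Delta]$.

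Next, move $L_0$ by a unitary transformation so that it is transverse to $L$. This changes neither the potentials nor $\Sigma$ and $\Sigma'$. The map $\sigma[z:z']=[z':z]$ lies in the connected group $\mathrm{PU}(2N)$, so it is the time-one map of a Hamiltonian. The chords correspond to the points of
\[
M\cap\sigma^{-1}(M)=\{[z:z']\mid z,z'\in\Gamma\cap\Gamma_0\}.
\]
This is a clean intersection, consisting of one circle $\{[e^{i\theta}z:z']\}$ for each ordered pair of points of $L\cap L_0$.

Along such a circle, $\xi$ has holonomy $h(x)$. Along its image $\{[z':e^{i\theta}z]\}$ under $\sigma$, the local system $\xi'$ has holonomy $h_0(y')$. The circle action preserves $M$ and $\sigma^{-1}(M)=L_0*L$, lifts to both spin structures, and is free and transitive on each circle. So it trivializes $\varepsilon$, and \eqref{eq:clean} has holonomy $h_0(y')/h(x)$.

After a small perturbation, filter $(C,\partial_0)$ by the action values of the circles. The graded pieces are sums of Morse complexes of circles with these coefficients, which are acyclic where $h(x)\neq h_0(y')$. Thus the homology of $(C,\partial_0)$ is supported on $\Sigma'$. By Proposition \ref{prop:invariance},
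\[
[\cO_\Delta]=\alpha+k[\cO_\Sigma]\quad\text{in }G_0(\Sigma)
\]
for some $k\in\Z$ and some $\alpha$ coming from $G_0(\Sigma')$.

Apply the Riemann--Roch map $G_0(\Sigma)\to\CH_*(\Sigma)_\Q$ of \cite[Section 18.3]{Ful98}. It commutes with pushforward along closed embeddings. It sends $[\cO_\Delta]$ to $[\Delta]$ and $[\cO_\Sigma]$ to $[\Sigma]$, because both virtual tangent bundles are trivial. Since $\dim\Sigma=2m-1>m$, taking components of dimension $m$ proves the proposition.
\end{proof}

\section{Proof of the main result}

We first deduce from Proposition \ref{prop:diagonal} that the only possible nontrivial constituent of $\H^{n-1}_!(Z_s;\C)$ is $\V_\C$. We then determine the multiplicities by Hodge theory.

\subsection{Convolution and Fourier transform}

For a smooth variety $X$, let $\Hol(X)$ be the category of holonomic algebraic $\mathcal D$-modules. We use the functors $f_!$ and $f_*$ on the bounded derived categories. They are normalized so that $\cO_X$ corresponds to $\C_X[\dim X]$ under the Riemann--Hilbert correspondence. For a morphism $\psi:\cM\to\cM'$, we denote by
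\[
f_\#\psi:f_!\cM\longrightarrow f_*\cM'
\]
the composition of $f_!\psi$ with the natural map $f_!\to f_*$ forgetting supports. Then $(f'f)_\#=f'_\#f_\#$. For a regular function $g$ on $X$, put $\cE^g:=(\cO_X,d+dg)$ and
\[
I(f,g):=\im\big(\mathcal H^0f_!\cE^g\to\mathcal H^0f_*\cE^g\big).
\]
Over a Zariski open subset of $\A^1$, the module $I(W,0)$ corresponds to the local system $\H^{n-1}_!(Z_s;\C)$.

The Fourier transform $\FT$ is an exact autoequivalence of $\Hol(\A^1)$ which exchanges $\cO_{\A^1}$ and the point module $\delta_0$. It is the integral transform with kernel $\cE^{st}$, and forgetting supports identifies its $!$-version with its $*$-version \cite[Appendix 2]{Mal91}. Let $j:\G\to\A^1$ be the inclusion. We consider the Serre quotient
\[
\cC:=\Hol(\G)/\langle\cO_\G\rangle\cong\Hol(\A^1)/\langle\cO_{\A^1},\delta_0\rangle,
\]
where the equivalence is given by $j^*$. Thus $\FT$ induces an autoequivalence of $\cC$.

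Let $\nu:\G\times\G\to\G$ be the multiplication, and let $y$ be the coordinate on $\G$. For $?\in\{!,*\}$, define $\Phi_?(\cM):=\nu_?(\cM\boxtimes\cE^y)$.

\begin{lemma}\label{lem:convolution}(Cf.~\cite[Section 5.2]{Kat90})
The functors $\Phi_!$ and $\Phi_*$ are exact. Forgetting supports identifies the functors that they induce on $\cC$, and this functor $\Phi$ is an autoequivalence of $\cC$.
\end{lemma}
\begin{proof}
Let $\mathrm{inv}$ be the inversion of $\G$. In the coordinates $s=1/x$ and $t=xy$ on $\G\times\G$, we have $y=st$. Hence $\Phi_?=j^*\circ\FT\circ j_?\circ\mathrm{inv}^*$, compatibly with forgetting supports. The functors $j_!$ and $j_*$ are exact since $j$ is an affine embedding. The kernel and cokernel of $j_!\to j_*$ are sums of copies of $\delta_0$. The lemma follows.
\end{proof}

Set $A_?:=h_?\cE^{\wW}$ and $K_?:=(h_0)_?\cE^{\wW_0}$. The formulas for $h_0$ and $\wW_0$ give
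\begin{equation}\label{eq:K}
K_?=\Phi_?^N(\delta_1),\qquad \nu_?(\cM\boxtimes K_?)=\Phi_?^N(\cM).
\end{equation}
In particular, $K_!$ and $K_*$ are concentrated in degree zero, and in $\cC$ both are isomorphic to $I(h_0,\wW_0)$.

\begin{prop}\label{prop:constituents}
Over a suitable Zariski open subset of $\C$, every irreducible constituent of the local system $\H_!^{n-1}(Z_s;\C)$ is trivial or isomorphic to $\V_\C$.
\end{prop}
\begin{proof}
On $X:=\wT\times\wT_0$, consider the functions $u=h(x)h_0(y)$ and $g=\wW(x)+\wW_0(y)$. Let $\delta:u_!\cE^g\to u_*\cE^g$ be the map forgetting supports. By \eqref{eq:K}, it is the composition $\Phi_!^NA_!\to\Phi_!^NA_*\to\Phi_*^NA_*$. So Lemma \ref{lem:convolution} yields
\begin{equation}\label{eq:first}
I(u,g)\cong\Phi^NI(h,\wW)\quad\text{in }\cC.
\end{equation}

We now compute $\delta$ in a second way. Define $f_1,f_2:X\to\G^2\times\A^1$ and $f:X\to\G\times\A^1$ by
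\[
f_1=(h,h_0,g),\qquad f_2=(h_0,h,g),\qquad f=(u,g).
\]
Thus $f=(\nu\times\mathrm{id})\circ f_1=(\nu\times\mathrm{id})\circ f_2$. Consider the closed subsets of $X\times X$ given by
\[
\widetilde\Sigma':=\{f_1(\xi)=f_2(\xi')\}\ \subset\ \widetilde\Sigma:=\{f(\xi)=f(\xi')\}.
\]
By \eqref{eq:weights} and Corollary \ref{cor:join}, $(t,\xi,\xi')\mapsto(t\cdot\xi,t\cdot\xi')$ is a finite map $\G\times\Sigma\to\widetilde\Sigma$. It takes $\G\times\Sigma'$ into $\widetilde\Sigma'$, and it takes $\G\times\Delta$ onto the diagonal $\Delta_X$ with degree $2N$. By Proposition \ref{prop:diagonal}, the Borel--Moore class $[\Delta_X]\in\H^{\mathrm{BM}}_{4N}(\widetilde\Sigma;\C)$ comes from $\H^{\mathrm{BM}}_{4N}(\widetilde\Sigma';\C)$.

Since $X$ is smooth of dimension $2N$, adjunction and base change give
\[
\Hom(f_{1!}\cO_X,f_{2*}\cO_X)=\H^{\mathrm{BM}}_{4N}(\widetilde\Sigma';\C),\qquad
\Hom(f_!\cO_X,f_*\cO_X)=\H^{\mathrm{BM}}_{4N}(\widetilde\Sigma;\C),
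\]
cf.~\cite[Section 8.6]{CG97}. Under these identifications, pushforward along $\widetilde\Sigma'\subset\widetilde\Sigma$ is $(\nu\times\mathrm{id})_\#$, and $[\Delta_X]$ is the map forgetting supports. Hence this map equals $(\nu\times\mathrm{id})_\#\psi$ for some $\psi:f_{1!}\cO_X\to f_{2*}\cO_X$.

Tensor $\psi$ with $\cE^s$, where $s$ is the coordinate on $\A^1$, and apply $\mathrm{pr}_\#$ for the projection $\mathrm{pr}:\G^2\times\A^1\to\G^2$. By the projection formula, we obtain a morphism
\[
\phi:A_!\boxtimes K_!\longrightarrow K_*\boxtimes A_*\qquad\text{with}\qquad \delta=\nu_\#\phi .
\]
The K\"unneth formula says that
\[
\Hom(A_!\boxtimes K_!,K_*\boxtimes A_*)=\bigoplus_i\Hom(A_!,K_*[i])\otimes\Hom(K_!,A_*[-i]).
\]
So $\phi$ factors through a finite sum of shifts of $K_*\boxtimes K_!$. Consequently, $\delta$ factors through a finite sum of shifts of the module $\Phi_!^N(K_*)$. Taking $\mathcal H^0$, we see that $I(u,g)$ is a subquotient of a sum of copies of this module. Comparing with \eqref{eq:first} and inverting $\Phi^N$, we conclude that every composition factor of $I(h,\wW)$ in $\cC$ occurs in $I(h_0,\wW_0)$.

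It remains to return to $W$. Let $[N]:\G\to\G$ be the $N$-th power map. By \eqref{eq:weights}, the base change of $h$ along $[N]$ is the projection $\G\times T\to\G$, and $\wW$ pulls back to $tW$. Therefore
\[
[N]^*I(h,\wW)\cong j^*\FT\big(I(W,0)\big),
\]
and likewise for $L_0$. The functor $[N]^*$ is exact and descends to $\cC$. Inverting $\FT$, we find that every composition factor of $I(W,0)$ other than $\cO_{\A^1}$ and $\delta_0$ occurs in $I(W_0,0)$. By Section \ref{sec:dwork}, the only nontrivial constituent of $\H^{n-1}(Y_s;\C)$ is $\V_\C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Choose a smooth projective compactification $\overline T$ of $T$ with simple normal crossing boundary, such that $W$ extends to a morphism $\overline T\to\mathbb P^1$. Let $U\subset\{s^N\neq N^N\}$ be a Zariski open set over which $\overline T$ and all boundary strata are smooth and Proposition \ref{prop:constituents} applies. For $s\in U$, the fiber $\overline Z_s$ is a smooth compactification of $Z_s$. We do not yet know that it is connected. We use Deligne's semisimplicity theorem, the theorem of the fixed part, and the global invariant cycle theorem \cite[Section 4]{Del71}. Let $r$ be the multiplicity of $\V_\C$ in the semisimple local system $\H^{n-1}(\overline Z_s;\C)$ on $U$.

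\medskip
\noindent\emph{Step 1: $\H^{n-1}_!(Z_s;\C)\cong\V_\C^{\oplus r}$.} Consider the Poincar\'e dual maps
\begin{equation}\label{eq:two_maps}
\H^{n-1}_c(Z_s;\C)\longrightarrow\H^{n-1}(\overline Z_s;\C)\longrightarrow\H^{n-1}(Z_s;\C).
\end{equation}
The constituents of their kernels and cokernels occur in the cohomology of the closed strata of $\overline Z_s\setminus Z_s$. These strata are smooth and projective of dimension at most $n-2$. By the monodromy theorem \cite{Lan73}, their local monodromies have Jordan blocks of size at most $n-1$, so $\V_\C$ is not among these constituents. Hence $\V_\C$ has multiplicity $r$ in both $\H^{n-1}(Z_s;\C)$ and $\H^{n-1}_!(Z_s;\C)$.

If $\H^{n-1}_!(Z_s;\C)$ had a trivial constituent, then by semisimplicity some invariant class on $\overline Z_s$ would restrict nontrivially to $Z_s$. This class comes from $\H^{n-1}(\overline T;\C)$. But the restriction $\H^{n-1}(\overline T;\C)\to\H^{n-1}(T;\C)$ vanishes, since the two groups are pure of the different weights $n-1$ and $2n-2$. Step 1 now follows from Proposition \ref{prop:constituents}.

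\medskip
\noindent\emph{Step 2: $r\geq1$.} By (P3) and \eqref{eq:period}, for large $|s|$ we have
\[
\frac1{(2\pi i)^n}\int_{|x_1|=\dots=|x_n|=1}\frac{\Omega}{s-W}=\varpi(s).
\]
Integration of $\Omega/(s-W)$ maps the local system $\H_n(T\setminus Z_s;\C)$ to the sheaf of holomorphic functions on $U$. The image contains $\varpi$ and all its analytic continuations, which span a copy of the self-dual irreducible local system $\V_\C$. By the Gysin sequence
\[
\H_{n-1}(Z_s;\C)\longrightarrow\H_n(T\setminus Z_s;\C)\longrightarrow\H_n(T;\C),
\]
$\V_\C$ is a constituent of $\H^{n-1}(Z_s;\C)$.

\medskip
\noindent\emph{Step 3: $r\leq1$.} The flat homomorphisms $\iota:\V_\C\to\H^{n-1}(\overline Z_s;\C)$ form the complexification of a rational Hodge structure of weight $0$ and dimension $r$. A nonzero element of type $(p,-p)$ is injective and shifts Hodge types by $(p,-p)$. Since $\V$ contains both types $(n-1,0)$ and $(0,n-1)$, we have $p=0$.

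Hence, for every $\iota$, the classes $\iota(\eta^0_s)$ form a holomorphic family of holomorphic top forms on the $\overline Z_s$. We can write
\[
\iota(\eta_s^0)=\varphi\,\eta_s
\]
for a holomorphic function $\varphi$ on $W^{-1}(U)\subset T$. The map $\iota\mapsto\varphi$ is linear and injective. We claim that $\varphi$ is constant.

By Schur's lemma, $\iota$ multiplies the flat Hermitian intersection form by a constant. So $\|\iota(\eta^0_s)\|$ is a constant multiple of $\|\eta^0_s\|$. By Fubini's theorem and \eqref{eq:integrable},
\[
\int_T|\varphi|^2(1+|W|)^{-\epsilon}\,|\Omega\wedge\overline\Omega|<\infty\qquad\text{for every }\epsilon>0.
\]
In particular, $\varphi$ is locally square integrable on $T$. It therefore extends holomorphically to $T$ and has a Laurent expansion $\sum_{v\in\Z^n}a_vx^v$. Put $\rho=(\log|x_1|,\dots,\log|x_n|)$. There is $b>0$ with $1+|W|\leq be^{b|\rho|}$, and Parseval's identity gives
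\[
\sum_v|a_v|^2\int_{\R^n}e^{2\langle v,\rho\rangle-\epsilon b|\rho|}\,d\rho<\infty .
\]
For $\epsilon<2/b$, the integral diverges for every $v\neq0$. So $\varphi$ is constant and $r\leq1$.

Thus $r=1$. A nonzero rational $\iota$, followed by restriction to $Z_s$, is an isomorphism of variations of Hodge structure from $\V$ to $\H^{n-1}_!(Z_s;\Q)$. It takes $\eta^0_s$ to a nonzero constant multiple of $\eta_s$. This proves (a).

\medskip
\noindent\emph{Step 4: the individual fibers.} A class of type $(n-1,0)$ on $\overline Z_s$ restricts to zero on the boundary, which has dimension $n-2$. By this and the dual statement, the maps \eqref{eq:two_maps} identify $\H^{n-1,0}(\overline Z_s)$ with the $(n-1,0)$-part of the interior cohomology. So $Z_s$ has geometric genus one for $s\in U$.

Now let $s_0$ be any number with $s_0^N\neq N^N$. By (P2), $W$ is a submersion along $Z_{s_0}$, so this fiber is smooth. It is nonempty because $W-s_0$ is not a monomial, by (P3). Every compact subset of $Z_{s_0}$ is a smooth limit of subsets of nearby fibers, and hence
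\[
\|\eta_{s_0}\|\leq\liminf_{U\ni s\to s_0}\|\eta_s\|<\infty .
\]
The second inequality follows from Step 3 and the local boundedness of $\|\eta^0_s\|$. A square integrable holomorphic top form extends to any smooth compactification. Since $\eta_{s_0}$ vanishes nowhere, every component of $Z_{s_0}$ has positive geometric genus.

After blowing up inside the boundary, we may assume that the closure $\overline Z$ of $Z_{s_0}$ in $\overline T$ is smooth. Let $\mathcal K$ be the canonical bundle of $\overline T$. Since $\overline T$ is rational and $n\geq2$, we have $\H^0(\mathcal K)=\H^1(\mathcal K)=0$. By adjunction, the space of holomorphic top forms on a smooth divisor $D\subset\overline T$ is therefore $\H^0(\mathcal K(D))$. The divisor $\overline Z$ is contained in a fiber, and this fiber is linearly equivalent to $\overline Z_s$ for general $s$. Thus
\[
\dim\H^0(\mathcal K(\overline Z))\leq\dim\H^0(\mathcal K(\overline Z_s))=1.
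\]
So $Z_{s_0}$ has a single component, of geometric genus one. This proves (b). \qed

\section{Applications to exact Lagrangian fillings}\label{sec:filling}

Let $\lambda$ be the standard Liouville form on $\C^N$. Its restriction to $\Gamma$ is closed and positive on the Hopf fibers, and its group of periods is $\Z$ because $\wW\neq0$. So it defines a fibration $\Gamma\to\R/\Z$ with connected fibers, and $\cL$ is one of these fibers. As a finite cover of $L$, it is a torus.

Suppose that $F$ is an exact filling of $\cL$. We may assume that $F$ is connected. Its cylindrical completion $\widehat F\subset\C^N$ meets $\Gamma$ cleanly along $\cL$. Let $\mathbb K=\Z_2$; if $F$ is spin, we also allow $\mathbb K=\C$.

\subsection{Strips between a filling and the lifted torus}

Perturb $\widehat F$ near $\cL$ by a small perfect Morse function on $\cL$. Equip $\Gamma$ and $\widehat F$ with rank one local systems $x$ and $\rho$. Since $F$ is exact and $\cL$ is connected, the area of a strip between $\Gamma$ and $\widehat F$ is close to an integer $k\geq0$, which we call its level. We only use the levels $0$ and $1$. These strips lie in a compact set by the monotonicity lemma, and no assumption on the Maslov class of $F$ is needed to count them.

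Let $\partial_k$ count the rigid strips of level $k$. Since $\widehat F$ bounds no nonconstant holomorphic disks, Lemma \ref{lem:lift} gives, as in \eqref{eq:curved},
\begin{equation}\label{eq:filling_curved}
\partial_0\partial_1+\partial_1\partial_0=\pm\wW(x).
\end{equation}
By Section \ref{sec:swap}, the strips of level $0$ stay in a small neighborhood $\mathcal U$ of $\cL$. Moreover, $\partial_0$ is the Morse differential of $\cL$ with coefficients in $(x^{-1}\rho)|_\cL\otimes\varepsilon$, for a fixed local system of signs $\varepsilon$. It vanishes when these coefficients are trivial. Hence
\begin{equation}\label{eq:vanishing}
x|_\cL=\varepsilon\otimes\rho|_\cL\quad\Longrightarrow\quad\wW(x)=0.
\end{equation}

For the rest of this subsection, take $\rho$ trivial and fix $x$ with $x|_\cL=\varepsilon$. Then $\partial_0=0$, and the chain module is $\H_*(\cL;\mathbb K)$. Let $S$ be a generic proper map to $\widehat F$ from a manifold with boundary, oriented if $\mathbb K=\C$. We assume that $S$ is a product with a cycle $S\cap\cL$ inside $\mathcal U$. Let $\m_k(S)$ count the rigid strips of level $k$ with a marked point on the $\widehat F$-side constrained to $S$. This is the usual cap action. By the description of level $0$ strips as gradient lines, $\m_0(S)$ is, up to signs, the intersection product with $[S\cap\cL]$. We write $\m_0(c)$ for this operator when $c=[S\cap\cL]\in\H_*(\cL;\mathbb K)$.

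No disk bubbles off in a one-dimensional moduli space of marked strips of level $1$. Indeed, the bubble would have Maslov index $2$, and the remaining marked strip would have virtual dimension $-1$. As $\partial_0=0$, counting the ends of these spaces gives
\begin{equation}\label{eq:cap}
\partial_1\m_0(S)\pm\m_0(S)\partial_1=\pm\m_1(\partial S).
\end{equation}
We identify the tangent space at $x$ to the torus of local systems on $\Gamma$ with $\H^1(\Gamma;\mathbb K)$.

\begin{lemma}\label{lem:commute}
Let $c\in\H_*(\cL;\mathbb K)$ be a nonzero homogeneous class such that $\m_0(c)$ commutes with $\partial_1$ up to sign. Then $d\wW_x(\zeta)=0$ for every $\zeta\in\H^1(\Gamma;\mathbb K)$ with $\zeta|_\cL\cap c=0$.
\end{lemma}
\begin{proof}
The derivative $e$ of $\partial_0$ with respect to $x$ in the direction $\zeta$ is, up to signs, the cap product with $\zeta|_\cL$. Thus $e\,\m_0(c)=0$. Equation \eqref{eq:filling_curved} is an identity of Laurent polynomials in $x$. Differentiating it at our point, where $\partial_0=0$, gives $e\partial_1+\partial_1e=\pm d\wW_x(\zeta)$. Therefore
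\[
\pm d\wW_x(\zeta)\,\m_0(c)=e\,\partial_1\m_0(c)=\pm e\,\m_0(c)\partial_1=0 .
\]
Finally, $\m_0(c)\neq0$ because it sends $[\cL]$ to $\pm c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:filling}}

\begin{prop}\label{prop:spin}
The restriction map $\H^*(F;\Z_2)\to\H^*(\cL;\Z_2)$ is injective. In particular, $F$ is orientable and spin.
\end{prop}
\begin{proof}
Take $\mathbb K=\Z_2$. For a generic point $p\in F\setminus\mathcal U$, apply \eqref{eq:cap} to a ray from $p$ to infinity crossing $\cL$ once. This gives
\[
\m_1(p)=\partial_1\m_0([\mathrm{pt}])+\m_0([\mathrm{pt}])\partial_1 .
\]
The right-hand side is independent of $p$. It is nonzero, since otherwise Lemma \ref{lem:commute} would make $x$ a critical point of $\wW$ over $\Z_2$, contrary to Lemma \ref{lem:lift}.

Suppose that a nonzero class restricts to zero on $\cL$. By Lefschetz duality, there are then two classes in $\H_*(F;\Z_2)$ with intersection number $1$. By Thom's theorem, they are represented by generic maps $S$ and $S'$ from closed manifolds to $F\setminus\mathcal U$. These meet in an odd number of points, so $\m_1(S\cap S')\neq0$.

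Consider the one-dimensional moduli spaces of strips of level $1$ with two ordered marked points on the $\widehat F$-side, constrained to $S$ and $S'$. The ends where the marked points collide are counted by $\m_1(S\cap S')$. A strip of level $0$ stays in $\mathcal U$ and cannot carry a marked point. So no disk bubbles off, and at every other end an unmarked strip of level $0$ breaks off. These ends cancel because $\partial_0=0$. Hence $\m_1(S\cap S')=0$, a contradiction.

The last assertion follows since $TF|_\cL$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filling}]
By Proposition \ref{prop:spin}, we may choose a spin structure on $F$ and take $\mathbb K=\C$. Suppose that a nonzero class $\gamma\in\H_1(\cL;\Z)$ vanishes in $\H_1(F;\Z)$. It bounds a compact oriented surface mapping to $F$. Extending this surface cylindrically, we get a proper map $S$ with $\partial S=\emptyset$ and $[S\cap\cL]=\gamma$. By \eqref{eq:cap} and Lemma \ref{lem:commute}, $d\wW_x$ vanishes on the annihilator of $\gamma$ in $\H^1(\Gamma;\C)$.

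The map $\H_1(\cL)\to\H_1(\Gamma)$ is injective, so the annihilators of two independent classes span $\H^1(\Gamma;\C)$. Since $\wW$ has no critical point, the kernel of $\H_1(\cL)\to\H_1(F)$ has rank at most one. Therefore the restrictions $\rho|_\cL$ of local systems on $F$ form a subgroup of $\Hom(\H_1(\cL),\C^*)$ of dimension at least $n-1$.

The restriction map $T\to\Hom(\H_1(\cL),\C^*)$ is an isogeny, as it is induced by the covering $\cL\to L$. By \eqref{eq:vanishing}, $Z_0$ contains a translate of a subtorus of dimension $n-1$. This translate is a component of $Z_0$ of geometric genus zero, which contradicts Theorem \ref{thm:main}.(b).
\end{proof}

\subsection{Fillable lifts}\label{sec:examples}

We finish by showing that both hypotheses of Theorem \ref{thm:filling} are needed. Push $\R^2\subset\C^2$ off the origin by a Hamiltonian isotopy with small support, and call the resulting Lagrangian plane $D$. Consider
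\begin{align*}
F_1&=\{(e^{-i\theta}z,\ e^{i\theta}|z|)\mid z\in D,\ \theta\in\R\}\subset\C^3,\\
F_2&=\{(e^{-2i\theta}z,\ \sqrt2\,e^{i\theta}|z|\,v)\mid z\in D,\ \theta\in\R,\ v\in S^3\subset\R^4\}\subset\C^6 .
\end{align*}
In each case the second entry determines the phase factor in the first, so $F_i$ is embedded. The $d\theta$-terms cancel in the pullback of $\lambda$, which therefore equals the pullback of $\lambda|_D$. So $F_i$ is an exact Lagrangian. It is conical outside a small ball, and thus it fills its connected link $\cL_i$.

Put $\Gamma_k(r):=\{e^{i\theta}v\mid v\in\R^k,\ |v|=r\}\subset\C^k$. This is an embedded monotone Lagrangian with minimal Maslov number $k$ and minimal area $\pi r^2/2$. For suitable radii $r$, the unions of the Hopf fibers through $\cL_1$ and $\cL_2$ are
\[
\Gamma_2(r)\times\{|z_3|=r\}\qquad\text{and}\qquad\Gamma_2(r)\times\Gamma_4(\sqrt2\,r),
\]
respectively. Hence $\cL_1$ is the lift of a nonmonotone Lagrangian torus in $\CP^2$, and $\cL_2$ is the lift of a monotone Lagrangian in $\CP^5$ with minimal Maslov number $2$.

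\begin{thebibliography}{BCSW24}
\small

\bibitem[AK18]{AK18} M.~Abouzaid and T.~Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018).

\bibitem[Aur07]{Aur07} D.~Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem[Bat93]{Bat93} V.~Batyrev, \emph{Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. 69 (1993).

\bibitem[BC09]{BC09} P.~Biran and O.~Cornea, \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. 13 (2009).

\bibitem[BC12]{BC12} P.~Biran and O.~Cornea, \emph{Lagrangian topology and enumerative geometry}, Geom. Topol. 16 (2012).

\bibitem[BCSW24]{BCSW24} K.~Blakey, S.~Chanda, Y.~Sun, and C.~Woodward, \emph{Augmentation varieties and disk potentials III}, arXiv:2401.13024.

\bibitem[BK13]{BK13} P.~Biran and M.~Khanevsky, \emph{A Floer--Gysin exact sequence for Lagrangian submanifolds}, Comment. Math. Helv. 88 (2013).

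\bibitem[BKK26]{BKK26} H.~Bae, J.~Kang, and S.~Kim, \emph{Rabinowitz Floer homology for Legendrian submanifolds in prequantization bundles}, arXiv:2606.31674.

\bibitem[BS83]{BS83} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem[CG97]{CG97} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[CHL19]{CHL19} C.-H.~Cho, H.~Hong, and S.-C.~Lau, \emph{Localized mirror functor constructed from a Lagrangian torus}, J. Geom. Phys. 136 (2019).

\bibitem[Cho04]{Cho04} C.-H.~Cho, \emph{Holomorphic discs, spin structures, and Floer cohomology of the Clifford torus}, Int. Math. Res. Not. (2004), no.~35.

\bibitem[CHW23]{CHW23} S.~Chanda, A.~Hirschi, and L.~Wang, \emph{Infinitely many monotone Lagrangian tori in higher projective spaces}, arXiv:2307.06934.

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

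\bibitem[DR11]{DR11} G.~Dimitroglou Rizell, \emph{Knotted Legendrian surfaces with few Reeb chords}, Algebr. Geom. Topol. 11 (2011).

\bibitem[DRG23]{DRG23} G.~Dimitroglou Rizell and R.~Golovko, \emph{Legendrian submanifolds from Bohr--Sommerfeld covers of monotone Lagrangian tori}, arXiv:1901.08415.

\bibitem[Flo89]{Flo89} A.~Floer, \emph{Witten's complex and infinite-dimensional Morse theory}, J. Differential Geom. 30 (1989).

\bibitem[FOOO09]{FOOO09} K.~Fukaya, Y.-G.~Oh, H.~Ohta, and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Stud. Adv. Math. 46, 2009.

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Kat90]{Kat90} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, 1990.

\bibitem[Kat09]{Kat09} N.~Katz, \emph{Another look at the Dwork family}, in: Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. 270, 2009.

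\bibitem[Lan73]{Lan73} A.~Landman, \emph{On the Picard--Lefschetz transformation for algebraic manifolds acquiring general singularities}, Trans. Amer. Math. Soc. 181 (1973).

\bibitem[Mal91]{Mal91} B.~Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Progr. Math. 96, 1991.

\bibitem[Oh93]{Oh93} Y.-G.~Oh, \emph{Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I}, Comm. Pure Appl. Math. 46 (1993); addendum, ibid. 48 (1995).

\bibitem[Po\'z99]{Poz99} M.~Po\'zniak, \emph{Floer homology, Novikov rings and clean intersections}, in: Northern California Symplectic Geometry Seminar, Amer. Math. Soc. Transl. Ser.~2, 196, 1999.

\bibitem[Pre26]{Pre26} \emph{Lagrangian tori in the complex projective plane}, preprint, arXiv:2612.22754.

\bibitem[She16]{She16} N.~Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016).

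\bibitem[Ton18]{Ton18} D.~Tonkonog, \emph{String topology with gravitational descendants, and periods of Landau--Ginzburg potentials}, arXiv:1801.06921.

\bibitem[TZ18]{TZ18} D.~Treumann and E.~Zaslow, \emph{Cubic planar graphs and Legendrian surface theory}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[Via16]{Via16} R.~Vianna, \emph{Infinitely many exotic monotone Lagrangian tori in $\mathbb{CP}^2$}, J. Topol. 9 (2016).

\end{thebibliography}

\end{document}
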